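\documentclass[reqno]{amsart}
\usepackage{amssymb,geometry,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\Gb}{\overline{\Gamma}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\intr}{int}

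\begin{document}

\title[A Lusin theorem for G\aa rding--Dirichlet operators]{A Lusin theorem and the failure of partial regularity for G\aa rding--Dirichlet operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monotonicity-duality method gives a unique continuous solution of the Dirichlet problem for $\gf(D^2u)=f$ on a ball, for every G\aa rding--Dirichlet polynomial $\gf$. We show that this solution need not satisfy the equation almost everywhere. We construct a complete G\aa rding--Dirichlet polynomial, satisfying the central ray hypothesis, for which every uniformly convex $C^2$ strict subsolution of $\gf(D^2u)=1$ agrees with a solution outside a set of arbitrarily small measure. The solution fails to be twice differentiable at almost every point of a compact set on which the two agree. Hence a concave, strictly elliptic, polynomial equation with constant coefficients can have a singular set of almost full measure. The proof combines comparison along curved polar submanifolds with a Nikodym family of such submanifolds, generated by a chaotic polynomial flow.
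\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper concerns the interior behavior of solutions of the Dirichlet problem
\begin{equation}\label{DP}
\gf(D^2u)=f\ \text{ in }\Omega,\qquad u=h\ \text{ on }\partial\Omega,
\end{equation}
where $\Omega$ is the unit ball of $\R^n$ and $f\ge0$ and $h$ are continuous. Here $\gf$ is a \emph{G\aa rding--Dirichlet polynomial}; that is, a homogeneous polynomial on the symmetric matrices $\cS(n)$ which is hyperbolic in the direction $I$ and whose open G\aa rding cone $\Gamma$ contains the positive definite matrices. We normalize $\gf(I)=1$. The class contains the real, complex, quaternionic and Lagrangian Monge--Amp\`ere operators and the $k$-Hessians.

The weak theory of \eqref{DP} is well understood. Comparison and existence are due to Harvey and Lawson \cite{HL09,HLG} for constant $f$, and were obtained in \cite{CP17,HL19} for continuous $f$. Cirant, Payne and Redaelli \cite{CPR} prove comparison for all fiberegular subequations with sufficient monotonicity, with hyperbolic polynomials as a main source of examples. These methods make no distinction between one G\aa rding--Dirichlet polynomial and another, and it is natural to ask whether some regularity theory has the same generality.

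Suppose that $\gf$ is \emph{complete}, meaning that its gradient is positive definite on $\Gamma$. If $m$ is the degree, then $\gf^{1/m}$ is analytic, concave and strictly elliptic on $\Gamma$. The ellipticity is not uniform, and Pogorelov's example shows that singularities can occur. The basic question is therefore the following one.

\begin{prob}\label{prob}
Let $\gf$ be complete. Is every continuous viscosity solution of $\gf(D^2u)=1$ smooth outside a closed null set? Does it at least satisfy the equation almost everywhere, in the sense of approximate derivatives?
\end{prob}

We answer both questions in the negative. Our operator is also \emph{$I$-central}; that is, its gradient at $I$ is a multiple of $I$. This is the central ray hypothesis, under which one has determinant majorization and Alexandrov estimates \cite{HLdet,HP}.

\begin{thm}[The Lusin property]\label{thm:main}
There exist a dimension $n$, a complete $I$-central G\aa rding--Dirichlet polynomial $\gf$ on $\cS(n)$ and a Lebesgue null set $E\subset\R^n$ with the following property. Let $Z\subset\Omega\setminus E$ be compact and let $\varphi\in C^2(\R^n)$ satisfy
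\begin{equation}\label{phi}
D^2\varphi>0\quad\text{and}\quad\gf(D^2\varphi)>1\qquad\text{on }\Ob.
\end{equation}
Then there exists $h\in C(\partial\Omega)$ such that, for every $f\in C(\Ob)$ with $0\le f\le1$, the solution $u_f\in C(\Ob)$ of \eqref{DP} satisfies:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $u_f=\varphi$ on $Z$;
\item $u_f$ has no second order Taylor expansion at any point of density of $Z$.
\end{enumerate}
\end{thm}

The name refers to Alberti's Lusin type theorem for gradients \cite{Al}. Taking $\varphi=|x|^2$, and $Z$ of almost full measure, one obtains the following statement.

\begin{cor}\label{cor:main}
Let $\gf$ be as in Theorem \ref{thm:main}, of degree $m$. For each $\eps>0$ there exists $h\in C(\partial\Omega)$ for which the solutions $u_0,u_1$ of \eqref{DP} with $f=0,1$ have the following properties at every point of $\Omega$ outside a set of measure less than $\eps$.
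\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Partial regularity fails.)} $u_1$ is not twice differentiable.
\item \textup{(The pointwise equation fails.)} $u_0$ and $u_1$ have approximate Hessian $2I$, at which $\gf$ equals $2^m$.
\item \textup{(The right-hand side is not seen.)} $u_0=u_1$.
\end{enumerate}
\end{cor}

We next compare these results with what is known. Concave uniformly elliptic equations have classical solutions by the Evans--Krylov theorem. Without concavity, solutions of uniformly elliptic equations are twice differentiable almost everywhere (Trudinger \cite{Tr}), and their singular set has dimension less than $n$ if the operator has a uniformly continuous derivative (Armstrong, Silvestre and Smart \cite{ASS}). Chu \cite{Chu} recently found singular sets of positive measure for nonconcave Lipschitz operators. His solutions are $C^{1,1}$ and satisfy the equation pointwise off a countable set.

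Without uniform ellipticity, Savin's theorem \cite{Sa} reduces Problem \ref{prob} to twice differentiability almost everywhere. The answer is positive for the real Monge--Amp\`ere equation, where Mooney \cite{Mo} found the sharp size of the singular set. It is positive for the $k$-Hessians by the work of Chaudhuri and Trudinger \cite{CT}, Shankar and Yuan \cite{SY} and Fan \cite{Fan}. Theorem \ref{thm:main} shows that these results cannot be derived from hyperbolicity and determinant majorization alone. For smooth boundary data there is a different, global theory; see \cite{Kr,PR}. Finally, Tran and Yu \cite{TY} found a continuous function which solves $H(Du)=c$ for a whole interval of constants $c$. Their $H$ is nonconvex and is chosen to fit the function. Our operator is a fixed polynomial with a convex subequation.

The proof has three ingredients. The first is a class of submanifolds, called \emph{polar leaves}, which play the role that complex submanifolds play in pluripotential theory. Subsolutions satisfy a maximum principle along them, and a strict subsolution can be lowered along them inside an arbitrarily thin neighborhood. The second is a one-parameter family of disjoint, almost conical leaves whose vertices fill $\Omega$, although their union $E$ has small dimension. This is a curved analogue of a Nikodym set; compression phenomena for curved families go back to Bourgain \cite{Bo} and Minicozzi and Sogge \cite{MS}. On the leaf with vertex $z\in Z$ we lower $\varphi$ to its tangent plane at $z$, and the maximum principle then pins the solution at $z$. The third ingredient is a determinantal polynomial for which such a family exists.

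The dimension and the degree in our construction are very large, and we obtain no modulus of continuity for the solutions. We do not decide Problem \ref{prob} for the classical geometric operators, nor whether the regular set of a solution can be empty.

The paper is organized as follows. Section \ref{sec:back} collects the background. Sections \ref{sec:leaves} and \ref{sec:lusin} contain the potential theory, and show that a Nikodym family implies the Lusin property. Section \ref{sec:operator} constructs the operator and completes the proof. Two auxiliary results used there are proved in Appendices \ref{AppA} and \ref{AppB}.

\section{Background notions on G\aa rding--Dirichlet operators}\label{sec:back}

We write $\pair AB=\tr(A^TB)$, and use $|\cdot|$ for Euclidean and Hilbert--Schmidt norms and $\|\cdot\|$ for operator norms.

\begin{defn}[Determinantal operators]\label{defn:det}
Let $\V$ be a Euclidean space of dimension $m\ge2$. Let $P:\V\to\cS(n)$ be a homogeneous quadratic map with $P(v)\ge0$ and $P(v)\ne0$ for each $v\neq0$. For $A\in\cS(n)$, define the symmetric endomorphism $\Phi(A)$ of $\V$ and the polynomial $\gf$ by
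\[
\pair{\Phi(A)v}{v}=\pair{P(v)}{A},\qquad \gf(A):=\frac{\det\Phi(A)}{\det\Phi(I)}.
\]
We also set $L_vu:=\pair{P(v)}{D^2u}$.
\end{defn}

Since $\Phi(I)>0$, the polynomial $\gf$ is hyperbolic in the direction $I$. Its G\aa rding eigenvalues are the eigenvalues of $\Phi(I)^{-1/2}\Phi(A)\Phi(I)^{-1/2}$, so that
\[
\Gamma=\{A:\Phi(A)>0\}\quad\text{and}\quad\Gb=\{A:\Phi(A)\ge0\}.
\]
Thus $\gf$ is a G\aa rding--Dirichlet polynomial. If some $P(v)$ is positive definite, then $\Phi(A)\ne0$ for every nonzero $A\ge0$, and hence $\gf$ is complete.

For $0\le f\in C(\Ob)$, put $\cF_x:=\{A\in\Gb:\gf(A)\ge f(x)\}$. A continuous function $u$ is a \emph{subsolution} of $\gf(D^2u)=f$ if $D^2\psi(x)\in\cF_x$ whenever a $C^2$ function $\psi$ touches $u$ from above at $x$. It is a \emph{supersolution} if $D^2\psi(x)\notin\intr\cF_x$ whenever $\psi$ touches $u$ from below at $x$, and a \emph{solution} if it is both. Subsolutions for $f=0$ are called \emph{$\Gb$-subharmonic}. Uniform limits of subsolutions are subsolutions.

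The inequality $\gf(A+\eta I)\ge\gf(A)+\eta^m$, for $A\in\Gb$ and $\eta>0$, shows that $\cF$ is fiberegular in the sense of \cite{CPR}. We will use the following known result.

\begin{thm}[Comparison and existence {\cite{HL09,CP17,HL19,CPR}}]\label{thm:known}
Let $\gf$ be a G\aa rding--Dirichlet polynomial and let $0\le f\in C(\Ob)$. If $u\in C(\Ob)$ is a subsolution, $w\in C(\Ob)$ is a supersolution and $u\le w$ on $\partial\Omega$, then $u\le w$ in $\Omega$. For each $h\in C(\partial\Omega)$, the problem \eqref{DP} has a unique solution in $C(\Ob)$.
\end{thm}

In Sections \ref{sec:leaves} and \ref{sec:lusin}, $\gf$ is any determinantal operator, and
\[
\cO:=\{A\in\Gamma:\gf(A)>1\}.
\]

\section{Polar leaves and the Lowering Theorem}\label{sec:leaves}

Submanifolds are smooth and embedded, but need not be closed. For a submanifold $M\subset\R^n$, we denote by $N_x$ the orthogonal projection onto the normal space at $x$.

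\begin{defn}[Polar leaves]\label{defn:leaf}
A submanifold $M$, together with a continuous field of unit vectors $\zeta:M\to\V$, is a \emph{polar leaf of order $\kappa$} if for each $x\in M$:
\begin{itemize}
\item[(L1)] $L_{\zeta(x)}\psi(x)=0$ for every $C^2$ function $\psi$ which vanishes on $M$ near $x$;
\item[(L2)] $\pair{P(v)}{N_x}=0$ only if $v\in\R\zeta(x)$;
\item[(L3)] $\pair{P(v)}{N_x}\ge\kappa\|N_xP(v)N_x\|$ for every $v\in\V$.
\end{itemize}
\end{defn}

By (L1), the formula $L_M\psi(x):=L_{\zeta(x)}\psi(x)$ defines an operator on $C^2(M)$, independent of the extension of $\psi$.

In a tubular neighborhood of $M$, write $x=\bar x+\rho e$, with $\bar x\in M$, $\rho\ge0$ and $e$ a unit normal at $\bar x$. For a unit vector $v\in\V$, put
\[
\tau^2:=\pair{P(v)}{N_{\bar x}}\quad\text{and}\quad v':=v-\pair{v}{\zeta(\bar x)}\zeta(\bar x).
\]

\begin{lem}\label{lem:dist}
If $M$ is a polar leaf then, uniformly on compact subsets of the tubular neighborhood,
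\begin{equation}\label{dist}
C^{-1}|v'|\le\tau\le C|v'|\quad\text{and}\quad\big|L_v(\rho^2/2)-\tau^2\big|\le C(\rho\tau+\rho^2).
\end{equation}
\end{lem}

\begin{proof}
One has $D(\rho^2/2)=\rho e$ and $D^2(\rho^2/2)=N_{\bar x}-\rho\,\mathrm{II}_e+O(\rho^2)$. Here $\mathrm{II}_e$ is the second fundamental form in the direction $e$, extended by zero on the normal space. By (L1) applied to $\rho^2$, and by (L2), the nonnegative quadratic form $v\mapsto\pair{P(v)}{N_{\bar x}}$ has kernel exactly $\R\zeta(\bar x)$. The first claim follows by compactness.

Near $\bar x$, write $M$ as a graph $x^N=G(x^T)$ over its tangent space. Applying (L1) to $\pair{x^N-G(x^T)}{e}$ gives $\pair{P(\zeta(\bar x))}{\mathrm{II}_e}=0$. Since $v=\pm\zeta(\bar x)+O(\tau)$, we obtain $|\pair{P(v)}{\mathrm{II}_e}|\le C\tau$, which is the second claim.
\end{proof}

The next result adapts a familiar device of pluripotential theory, namely the use of almost plurisubharmonic functions with logarithmic poles along a submanifold; see for example \cite{De}.

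\begin{thm}[Lowering Theorem]\label{thm:lower}
Let $M$ be a polar leaf of order $4$, and let $u\in C^2(\R^n)$ satisfy $D^2u\in\cO$ on $\Ob$. Let $b\in C^2_c(M)$ satisfy
\[
b\ge0\ \text{ on }M\quad\text{and}\quad L_M(u-b)>0\ \text{ on }M\cap\Ob.
\]
Then for each open set $U\supset\supp b$ and each $\eta>0$ there exists $\hat u\in C^2(\R^n)$ such that $\hat u-u$ has compact support in $U$ and
\[
D^2\hat u\in\cO\ \text{ on }\Ob,\qquad\hat u=u-b\ \text{ on }M,\qquad|\hat u-u|\le\max b+\eta.
\]
\end{thm}

\begin{proof}
We may assume that $U$ lies in a tubular neighborhood of $M$ in which $\rho\le1$. Extend $b$ to $\tilde b\in C_c^2(U)$ with $0\le\tilde b\le\max b$. Choose $\chi\in C_c^\infty(U;[0,1])$ equal to $1$ near $\supp\tilde b$. Fix a smooth nonincreasing function $\phi:\R\to[0,1]$ with $\phi(0)=1$ and $\phi=0$ on $[1,\infty)$. For small $\eps>0$, set
\[
\varrho^2:=\rho^2+e^{-2/\eps},\qquad\lambda:=\log\big(e^{2/\eps}\varrho^2\big),\qquad
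\hat u:=u-\tilde b\,\phi(\eps\lambda)+\eps^{3/2}\chi^2\lambda.
\]
Since $\lambda=0$ on $M$ and $0\le\lambda\le3/\eps$, only the condition $D^2\hat u\in\cO$ on $\Ob\cap\supp\chi$ requires proof. In what follows $v$ is a unit vector, and the constants do not depend on $v$ or $\eps$.

Put $a:=\tau/\varrho$. By (L3), $\pair{P(v)e}{e}\le\tau^2/4$. Since $D\lambda=2\rho e/\varrho^2$ and $\rho\le\varrho$, this inequality and \eqref{dist} give
\[
\pair{P(v)D\lambda}{D\lambda}\le a^2,\qquad
L_v\lambda=\frac{2L_v(\rho^2/2)}{\varrho^2}-\pair{P(v)D\lambda}{D\lambda}\ge\frac{a^2}{2}-C.
\]
By the Cauchy--Schwarz inequality for $P(v)$,
\[
L_v(\chi^2\lambda)\ge\tfrac12\chi^2a^2-C\chi a-C/\eps\ge\tfrac14\chi^2a^2-C/\eps.
\]
Since $-\tilde b\phi'\ge0$ and $\chi=1$ on $\supp\tilde b$, we have in the same way
\[
L_v\big(-\tilde b\,\phi(\eps\lambda)\big)\ge-\phi(\eps\lambda)L_v\tilde b-C\eps-C\eps\chi a-C\eps^2\chi^2a^2.
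\]
Now $C\eps\chi a\le\frac1{16}\eps^{3/2}\chi^2a^2+C'\sqrt\eps$. Hence, for small $\eps$,
\begin{equation}\label{key}
L_v\hat u\ge L_vu-\phi(\eps\lambda)L_v\tilde b+\tfrac18\eps^{3/2}\chi^2a^2-C\sqrt\eps.
\end{equation}

Consider first the points of $\Ob\cap\supp\chi$ which lie outside $\supp\tilde b$, or at which $\eps\lambda\ge1$. There \eqref{key} gives $\Phi(D^2\hat u)\ge\Phi(D^2u)-C\sqrt\eps\,I$. Since $D^2u(\Ob)$ is a compact subset of $\cO$, we have $D^2\hat u\in\cO$ for small $\eps$.

At the remaining points, $\chi=1$ and $\varrho^2\le e^{-1/\eps}$. As $\eps\to0$, these points approach the compact set $M\cap\supp\tilde b\cap\Ob$, on which $L_Mu$ and $L_M(u-b)$ are positive. The first two terms on the right of \eqref{key} form a convex combination of $L_vu$ and $L_v(u-\tilde b)$. For some $c_0>0$ and all small $\eps$, their sum is therefore at least
\[
2c_0-C|v'|\ge\tfrac32c_0-C'|v'|^2.
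\]
By \eqref{dist}, $a^2\ge C^{-1}e^{1/\eps}|v'|^2$. It follows that
\[
\Phi(D^2\hat u)\ge c_0I+K_\eps\big(I-\zeta(\bar x)\otimes\zeta(\bar x)\big),\qquad\text{where }K_\eps\to\infty\text{ as }\eps\to0.
\]
The right-hand side is positive definite, and its determinant tends to infinity because $m\ge2$. So $D^2\hat u\in\cO$ at these points as well.
\end{proof}

\section{The Lusin property by comparison along Nikodym families}\label{sec:lusin}

\subsection{Nikodym families and comparison along their leaves}

\begin{defn}[Nikodym families]\label{defn:nik}
A \emph{Nikodym family} consists of a compact manifold $\Sigma$, a smooth injective immersion $\iota:\R\times\R\times\Sigma\to\R^n$, a continuous field of unit vectors $\zeta:\R\times\R\times\Sigma\to\V$ and a continuous curve $z:\R\to\R^n$ such that:
\begin{itemize}
\item[(N1)] $z([-1,1])\supset\Omega$;
\item[(N2)] $C^{-1}e^{-t}\le|\iota(\theta,t,\sigma)-z(\theta)|\le Ce^{-t}$ for all $(\theta,t,\sigma)$;
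\item[(N3)] each $S_\theta:=\iota(\{\theta\}\times\R\times\Sigma)$, with the field $\zeta$, is a polar leaf of order $5$;
\item[(N4)] $\tr P(\zeta)>2\|P(\zeta)\|$ everywhere.
\end{itemize}
We denote the image of $\iota$ by $E$.
\end{defn}

By (N2), each $S_\theta$ is embedded, and its closure is obtained by adding the \emph{vertex} $z(\theta)$. By (L2) and (L3) it has codimension at least $5$, so $E$ is a null set.

\begin{remark}\label{rem:union}
If $\cU\Subset\R\times\R\times\Sigma$ is open, then $M=\iota(\cU)$ is a polar leaf of order $4$. Indeed, (L1) is inherited from the $S_\theta$. The normal projections of $M$ and $S_\theta$ are related by $N^M=N^S-e\otimes e$, where $e$ is a unit normal of $S_\theta$. Thus
\[
\pair{P(v)}{N^M}\ge\tfrac45\pair{P(v)}{N^S}\ge4\|N^SP(v)N^S\|\ge4\|N^MP(v)N^M\|,
\]
which gives (L2) and (L3). Notice also that, at a point of $S_\theta$, the value of $L_M\psi$ depends only on the restriction of $\psi$ to $S_\theta$.
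\end{remark}

The following lemma is a restriction result in the spirit of \cite{HLres}.

\begin{lem}[Comparison along a leaf]\label{lem:comp}
Let $u\in C(\Ob)$ be $\Gb$-subharmonic in $\Omega$, let $\ell$ be affine and suppose that $z(\theta)\in\Omega$. Then
\[
u\le\ell\ \text{ on }S_\theta\cap\partial\Omega\quad\Longrightarrow\quad u\le\ell\ \text{ on }\overline{S_\theta}\cap\Ob.
\]
\end{lem}

\begin{proof}
Suppose not. By continuity, $u>\ell$ at some point of $S_\theta\cap\Omega$. Put $\psi:=\ell-\eps\log(|x-z(\theta)|/2)$, so that $\psi\ge\ell$ on $\Ob$ and $\psi\to+\infty$ at the vertex. For small $\eps>0$, the restriction of $u-\psi$ to $S_\theta\cap\Ob$ attains a positive maximum at some $x_0\in S_\theta\cap\Omega$.

Let $\rho$ refer to $S_\theta$, and let $x_k$ maximize $u-\psi-|x-x_0|^4-k\rho^2$ on a small closed ball about $x_0$. As usual, $x_k\to x_0$ and $k\rho^2(x_k)\to0$. For large $k$, subharmonicity gives
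\[
L_{\zeta(\bar x_k)}\big(\psi+|x-x_0|^4+k\rho^2\big)(x_k)\ge0.
\]
By \eqref{dist} with $\tau=0$, the last term contributes $O(k\rho^2(x_k))$. Hence $L_{\zeta(x_0)}\psi(x_0)\ge0$. On the other hand, (N4) gives
\[
L_{\zeta(x_0)}\psi(x_0)\le-\eps\,\frac{\tr P(\zeta(x_0))-2\|P(\zeta(x_0))\|}{|x_0-z(\theta)|^2}<0.\qedhere
\]
\end{proof}

\subsection{Subsolutions which are affine on the leaves}

Fix a Nikodym family, a nonempty compact set $Z\subset\Omega\setminus E$ and a function $\varphi$ as in \eqref{phi}. The set $K:=\{\theta\in[-1,1]:z(\theta)\in Z\}$ is compact, and $z(K)=Z$. Let $\ell_\theta$ be the first order Taylor polynomial of $\varphi$ at $z(\theta)$, and let $A_\theta:=\varphi-\ell_\theta$. For $\theta\in K$ and $x\in\Ob$ we have
\begin{equation}\label{A}
C_1^{-1}|x-z(\theta)|^2\le A_\theta\le C_1|x-z(\theta)|^2\quad\text{and}\quad DA_\theta\otimes DA_\theta\le C_1A_\theta\,D^2\varphi.
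\end{equation}

\begin{lem}\label{lem:w}
For each $\mu>0$ there exist $r'>0$ and $w\in C^2(\R\times\R^n)$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $w(\theta,\cdot)\le\varphi$ on $\R^n$ for all $\theta$;
\item for all $\theta$ near $K$, one has $D^2_xw(\theta,\cdot)>0$ on $\Ob$, and $w(\theta,x)=\varphi(x)$ if $|x-z(\theta)|\le r'$;
\item for $\theta\in K$, one has $0<w(\theta,\cdot)-\ell_\theta<\mu$ on $\Ob\setminus\{z(\theta)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\beta:\R\to[0,1]$ be smooth, with $\beta=0$ on $(-\infty,1]$ and $\beta=1$ on $[2,\infty)$. Define $\psi$ by
\[
\psi(0)=0,\qquad\psi'(s)=\exp\Big(-\frac1{2C_1}\int_0^s\beta(s')\frac{ds'}{s'}\Big),
\]
and put $\psi_\eps(s):=\eps\psi(s/\eps)$. Then $\psi_\eps(s)\le s$, with equality for $s\le\eps$. Moreover $\psi_\eps'>0$ and $|s\psi_\eps''|\le\psi_\eps'/(2C_1)$, and $\psi_\eps\to0$ locally uniformly on $[0,\infty)$ as $\eps\to0$.

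Fix $\eps$ with $\psi_\eps(4C_1)<\mu/2$. Fix $r'$ so small that $A_\theta\le\eps/2$ when $\theta\in K$ and $|x-z(\theta)|\le r'$. By \eqref{A}, for $\theta\in K$ the Hessian of $\ell_\theta+\psi_\eps(A_\theta)$ is at least $\frac12\psi_\eps'(A_\theta)D^2\varphi>0$ on $\Ob$. The family $\ell_\theta$ is only continuous in $\theta$, so we set
\[
w(\theta,\cdot):=\hat\ell_\theta+\psi_\eps(\varphi-\hat\ell_\theta),
\]
where $\hat\ell_\theta$ is a smooth family of affine functions whose coefficients are uniformly close to those of $\ell_\theta$ on $K$. Property (i) is clear. If the approximation is close enough, then (ii) holds by compactness. Property (iii) follows from (ii) and \eqref{A} where $|x-z(\theta)|\le r'$, and by compactness elsewhere.
\end{proof}

\begin{prop}\label{prop:sub}
There exists a subsolution $\underline u\in C(\Ob)$ of $\gf(D^2u)=1$ such that $\underline u=\ell_\theta$ on $\overline{S_\theta}\cap\Ob$ for every $\theta\in K$.
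\end{prop}

\begin{proof}
Let $\mu_j:=2^{2-j}C_1$. We construct $\varphi_j\in C^2(\R^n)$ with $|\varphi_{j+1}-\varphi_j|\le2\mu_j$ such that
\begin{equation}\label{ind}
D^2\varphi_j\in\cO\ \text{ on }\Ob,\qquad\varphi_j=\varphi\ \text{ near }Z,\qquad0<\varphi_j-\ell_\theta\le\mu_j\ \text{ on }S_\theta\cap\Ob\ \ (\theta\in K).
\end{equation}
The uniform limit is then the required function. We start with $\varphi_0=\varphi$, and suppose that $\varphi_j$ has been found.

\smallskip
\noindent\emph{Step 1: the new values on the leaves.} Choose $r>0$ such that $\varphi_j=\varphi$ within distance $2r$ of $Z$. Consider the closed set
\[
Y:=\{(\theta,t,\sigma):\theta\in K,\ \iota(\theta,t,\sigma)\in\Ob\},
\]
and write $x=\iota(\theta,t,\sigma)$. By (N2), the part of $Y$ where $|x-z(\theta)|\ge r$ is compact. Hence there is $\mu\in(0,\mu_{j+1})$ with $\varphi_j-\ell_\theta\ge\mu$ on that part. Take $w$ and $r'<r$ from Lemma \ref{lem:w}, and put
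\[
b_0(\theta,t,\sigma):=\varphi_j(x)-w(\theta,x).
\]
Near a point of $Y$ with $|x-z(\theta)|<r$ we have $b_0=\varphi-w\ge0$. At the other points of $Y$ we have $b_0>0$ by (iii). Also $b_0<\mu_j$ on $Y$. Thus $0\le b_0\le\mu_j$ on a neighborhood of $Y$. Finally, $b_0=0$ if $\theta$ is near $K$ and $|x-z(\theta)|\le r'$.

\smallskip
\noindent\emph{Step 2: cutting off.} Let $b:=\vartheta_1(\theta)\vartheta_2(x)b_0$, where $\vartheta_1,\vartheta_2$ are smooth with values in $[0,1]$, equal to $1$ near $K$ and near $\Ob$ respectively, and supported in small neighborhoods of these sets. By (N2) and Step 1, if the neighborhoods are small enough, then $b$ has compact support and $0\le b\le\mu_j$. Moreover $b=b_0$ on $Y$.

Choose an open set $\cU$ with $\supp b\subset\cU\Subset\R\times\R\times\Sigma$, and regard $b$ as a function on $M:=\iota(\cU)$. On $M\cap S_\theta$, near $\Ob$, one has
\[
\varphi_j-b=(1-\vartheta_1(\theta))\varphi_j+\vartheta_1(\theta)w(\theta,\cdot).
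\]
By Remark \ref{rem:union} and (ii), it follows that $L_M(\varphi_j-b)>0$ on $M\cap\Ob$.

\smallskip
\noindent\emph{Step 3: lowering.} The set $X:=Z\cup\iota(Y\setminus\cU)$ is compact by (N2). It is disjoint from $M$, since $\iota$ is injective and $Z\cap E=\emptyset$. Apply Theorem \ref{thm:lower} to $\varphi_j$ and $b$, with $U=\R^n\setminus X$ and $\eta=\mu_j$, and call the result $\varphi_{j+1}$. Then $\varphi_{j+1}=\varphi$ near $Z$. On $Y\cap\cU$ we have $\varphi_{j+1}=\varphi_j-b=w$. On $Y\setminus\cU$ we have $b_0=0$, so again $\varphi_{j+1}=\varphi_j=w$. By (iii), this proves \eqref{ind} for $j+1$.
\end{proof}

\begin{thm}[Nikodym families imply the Lusin property]\label{thm:lusin}
If a determinantal operator $\gf$ admits a Nikodym family with image $E$, then $\gf$ and $E$ have the property stated in Theorem \ref{thm:main}.
\end{thm}

\begin{proof}
Let $h:=\underline u|_{\partial\Omega}$. Since $f\le1$, Theorem \ref{thm:known} gives $u_f\ge\underline u$. Since $u_f$ is $\Gb$-subharmonic, Lemma \ref{lem:comp} gives $u_f\le\ell_\theta$ on $\overline{S_\theta}\cap\Ob$ for $\theta\in K$. Therefore
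\begin{equation}\label{pinned}
u_f=\ell_\theta\quad\text{on }\overline{S_\theta}\cap\Ob,\qquad\theta\in K.
\end{equation}
At the vertices, this is statement (a).

Let $z(\theta)$, with $\theta\in K$, be a point of density of $Z$. By (a), a second order Taylor polynomial of $u_f$ at $z(\theta)$ would have to be that of $\varphi$. We would then have $\varphi-u_f=o(|x-z(\theta)|^2)$. But \eqref{pinned} and \eqref{A} give $\varphi-u_f\ge C_1^{-1}|x-z(\theta)|^2$ along $S_\theta$. This proves (b).
\end{proof}

\section{A G\aa rding--Dirichlet operator with a Nikodym family}\label{sec:operator}

The leaves will be small perturbations of the cone over the Veronese manifold. The cross-section of size $e^{-t}$ is translated and linearly distorted according to the state at time $t$ of a chaotic flow. The translations make the vertices fill a ball. The distortion records the state of the flow in the tangent plane, and this allows a single operator with constant coefficients to serve all the leaves.

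\subsection{The Veronese cone}

Let $\E\cong\R^n$ be the space of traceless symmetric $d\times d$ matrices, so that $n=d(d+1)/2-1$. Give $\mathfrak{so}(d)$ the invariant inner product for which the matrices $e_je_k^T-e_ke_j^T$, $j<k$, form an orthonormal basis $(J_\alpha)$. For $X\in\E$, define $R(X):\mathfrak{so}(d)\to\E$ by $R(X)J:=[J,X]$. For symmetric $X$ one computes
\[
\sum_\alpha J_\alpha^2=-(d-1)I\quad\text{and}\quad\sum_\alpha J_\alpha XJ_\alpha=X-(\tr X)I.
\]
Since also $\|J\|\le1$ for each unit vector $J\in\mathfrak{so}(d)$, we have for $X\in\E$
\begin{equation}\label{casimir}
\sum_\alpha[J_\alpha,[J_\alpha,X]]=-2dX,\qquad|R(X)|^2=2d|X|^2,\qquad\|R(X)\|\le2|X|.
\end{equation}

The \emph{Veronese manifold} is the orbit $\Sigma:=\{\sigma=\omega\omega^T-I/d:\ \omega\in\R^d,\ |\omega|=1\}$, of dimension $d-1$. With $\Pi:=I-\omega\omega^T$, its tangent space is
\[
T_\sigma\Sigma=\{\xi\omega^T+\omega\xi^T:\xi\perp\omega\}=\{X\in\E:\Pi X\Pi=0\},
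\]
and $\frac12R(\sigma)R(\sigma)^T$ is the orthogonal projection onto it. The orthogonal projection onto $(T_\sigma\Sigma\oplus\R\sigma)^\perp$ has rank $n-d$ and is given by
\[
Q_\sigma X=\Pi X\Pi-\frac{\pair X\Pi}{d-1}\,\Pi.
\]

Every normal vector of $\Sigma$ is produced by its curvature. More precisely, put
\[
\gamma_{\alpha\beta}(X,\sigma):=\tfrac12\pair{XJ_\alpha\omega}{J_\beta\omega}.
\]
This is symmetric in $\alpha,\beta$, linear in $X$ and affine in $\sigma$. We have
\[
\Pi[J_\alpha,[J_\beta,\sigma]]\Pi=J_\alpha\omega(J_\beta\omega)^T+J_\beta\omega(J_\alpha\omega)^T\quad\text{and}\quad\sum_\alpha J_\alpha\omega(J_\alpha\omega)^T=\Pi,
\]
and therefore
\begin{equation}\label{curv}
\sum_{\alpha,\beta}\gamma_{\alpha\beta}(X,\sigma)[J_\alpha,[J_\beta,\sigma]]\equiv X\pmod{T_\sigma\Sigma},\qquad X\in\E.
\end{equation}

The next two lemmas are proved in the appendices. Let $\Y:=\E^7$, with elements $y=(y_0,\dots,y_6)$, and let $\T:=(S^1)^3\subset\R^6$.

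\begin{lem}[Transversal distortions]\label{lem:matrices}
For all large $d$ there exist linear maps $\Lambda_1,\dots,\Lambda_6$ of $\E$ such that $W(y):=R(y_0)+\sum_{i=1}^6\Lambda_iR(y_i)$ satisfies $\|W(y)\|\le15|y|$ for all $y\in\Y$, and
\[
|Q_\sigma W(y)|\ge\tfrac14\sqrt d\,|y|\qquad\text{whenever }\sigma\in\Sigma\text{ and }y_0\perp\sigma.
\]
\end{lem}

\begin{lem}[Peano curves from polynomial flows]\label{lem:peano}
For each $n$ there exist a polynomial vector field $F$ on $\R^6$ tangent to $\T$, a polynomial map $V:\R^6\to\R^n$ and a smooth family $\eta_\theta:\R\to\T$, $\theta\in\R$, of solutions of $\dot\eta=F(\eta)$ with the following property. For each $c\in\R^n$ with $|c|\le1/20$, the image of
\[
[-1,1]\ni\theta\longmapsto c\theta+\int_0^\infty e^{-t}V(\eta_\theta(t))\,dt
\]
contains the ball $B_{1/2}(0)$.
\end{lem}

We fix $d\ge20\cdot75^2$ and the $\Lambda_i$ as in Lemma \ref{lem:matrices}. We then fix $F$, $V$ and $\eta_\theta$ for the resulting $n$. A small parameter $\delta>0$ will be chosen next, and the vector $c$ last.

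\subsection{The leaves}

For $\eta\in\T$, put $T_\eta:=\mathrm{Id}+\delta\sum_{i=1}^6\eta_i\Lambda_i$, and define
\begin{align*}
\iota(\theta,t,\sigma)&:=\delta c\theta+\delta\int_0^te^{-t'}V(\eta_\theta(t'))\,dt'+e^{-t}T_{\eta_\theta(t)}\sigma,\\
z(\theta)&:=\delta c\theta+\delta\int_0^\infty e^{-t'}V(\eta_\theta(t'))\,dt'.
\end{align*}
We call $s=(\eta,\sigma)=(\eta_\theta(t),\sigma)\in\T\times\Sigma$ the \emph{state} of the point $\iota(\theta,t,\sigma)$. Differentiation gives $\partial_t\iota=-e^{-t}T_\eta\nu(s)$, where
\[
\nu(s):=\sigma-\delta T_\eta^{-1}q(s)\quad\text{and}\quad q(s):=V(\eta)+\sum_{i=1}^6F_i(\eta)\Lambda_i\sigma.
\]
For small $\delta$, each $\iota(\theta,\cdot,\cdot)$ is therefore an immersion, with the $d$-dimensional tangent space
\begin{equation}\label{tangent}
\mathcal T(s)=T_\eta\big(T_\sigma\Sigma\oplus\R\nu(s)\big).
\end{equation}
The projection $N_s$ onto $\mathcal T(s)^\perp$ converges to $Q_\sigma$ as $\delta\to0$, uniformly in $s$.

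\begin{lem}\label{lem:inj}
For each small $\delta>0$ and almost every $c\in\R^n$, the map $\iota$ is an injective immersion and satisfies \textup{(N2)}.
\end{lem}

\begin{proof}
With $r=e^{-t}$, we have $\iota-z(\theta)=r\sigma+\delta rp$, where
\[
p(\theta,t,\sigma):=\sum_{i=1}^6\eta_{\theta,i}(t)\Lambda_i\sigma-\int_0^\infty e^{-t'}V(\eta_\theta(t+t'))\,dt'.
\]
The map $p$ and its first derivatives in $(t,\sigma)$ are bounded independently of $\theta$, $\delta$ and $c$. This gives (N2). Since
\[
|r\sigma-r'\sigma'|^2=(r-r')^2|\sigma|^2+rr'|\sigma-\sigma'|^2,
\]
it also shows that $rp$ is a uniformly Lipschitz function of $r\sigma$. So each $\iota(\theta,\cdot,\cdot)$ is injective for small $\delta$.

Write $\iota=\delta c\theta+\iota_0$. If two leaves with $\theta\ne\theta'$ meet, then
\[
\delta c=-\frac{\iota_0(\theta,t,\sigma)-\iota_0(\theta',t',\sigma')}{\theta-\theta'}.
\]
If $\iota$ fails to be an immersion at some point, then $\delta c\in-\partial_\theta\iota_0+\mathcal T(s)$ there. The excluded vectors $c$ thus lie in smooth images of manifolds of dimensions $2d+2$ and $2d+1$. Both dimensions are less than $n$.
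\end{proof}

\subsection{The operator}

Consider the symmetric matrix
\[
g(s):=(\det T_\eta)\Big(\mathrm{Id}+2d\delta\,\gamma\big(T_\eta^{-1}q(s),\sigma\big)\Big).
\]
By \eqref{casimir} and \eqref{curv},
\begin{equation}\label{drift}
\sum_{\alpha,\beta}g_{\alpha\beta}(s)[J_\alpha,[J_\beta,\sigma]]\equiv-2d(\det T_\eta)\,\nu(s)\pmod{T_\sigma\Sigma}.
\end{equation}
By Cramer's rule, $g=\mathrm{Id}+\sum_{k=1}^n\delta^kg_k(s)$, where the $g_k$ are symmetric matrices of polynomials in $s$ which do not depend on $\delta$.

We must now realize these coefficients through a \emph{quadratic} map $P$. We do so by passing to symmetric tensors, as in the symmetric extensions of \cite{DPS}. Put
\[
y(s):=(\sigma,\eta_1\sigma,\dots,\eta_6\sigma)\in\Y\quad\text{and}\quad W_\delta(y):=W(y_0,\delta y_1,\dots,\delta y_6).
\]
Then $|y(s)|$ is constant and $W_\delta(y(s))=T_\eta R(\sigma)$. On the set $y(\T\times\Sigma)$, the forms $\tr y_0^2$ and $\tr y_0^3$ equal the nonzero constants $(d-1)/d$ and $(d-1)(d-2)/d^2$. On this set, $\sigma=y_0$ and $\eta_i=\frac d{d-1}\pair{y_i}{y_0}$. Multiplying monomials by suitable powers of the two forms, we see that any polynomial in $s$ is the restriction of a homogeneous polynomial in $y$ of any sufficiently large degree.

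Consequently there exist an integer $D\ge1$ and symmetric matrices $H_k$, independent of $\delta$, with
\[
\sum_{a,b}(H_k)_{\alpha a,\beta b}\,y^ay^b=|y|^{2D}(g_k)_{\alpha\beta}(s)\qquad\text{at }y=y(s).
\]
Here $y^a$ are the coordinates of $y^{\otimes D}$ in an orthonormal basis $(e_a)$ of $\Y^{\otimes D}$. Let $G:=\mathrm{Id}+\sum_k\delta^kH_k$. For small $\delta$,
\begin{equation}\label{G}
\tfrac12\,\mathrm{Id}\le G\le2\,\mathrm{Id}.
\end{equation}
Let $\V_0\subset\Y\otimes\Y^{\otimes D}$ be the space of totally symmetric tensors of order $D+1$. For $v=\sum_av_a\otimes e_a\in\V_0$, define
\[
P_0(v):=\sum_{\alpha,\beta,a,b}G_{\alpha a,\beta b}\,\big(W_\delta(v_a)J_\alpha\big)\otimes\big(W_\delta(v_b)J_\beta\big)\ge0,\qquad
\zeta(s):=\Big(\frac{y(s)}{|y(s)|}\Big)^{\otimes(D+1)}.
\]
By the choice of $G$,
\begin{equation}\label{Pzeta}
P_0(\zeta(s))=|y(s)|^{-2}\sum_{\alpha,\beta}g_{\alpha\beta}(s)\,T_\eta[J_\alpha,\sigma]\otimes T_\eta[J_\beta,\sigma].
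\end{equation}

\begin{prop}\label{prop:leaf}
For small $\delta$, the map $P_0$ satisfies the conditions of Definition \ref{defn:det}, and \textup{(N3)} and \textup{(N4)} hold for $P_0$ and $\zeta$.
\end{prop}

\begin{proof}
\emph{Property} (N4). As $\delta\to0$, the matrix \eqref{Pzeta} converges uniformly to a fixed positive multiple of a projection of rank $d-1>2$.

\smallskip
\emph{Property} (L1). Let $\psi$ vanish on $S_\theta$ near a point with state $s$, and let $r=e^{-t}$. For $J\in\mathfrak{so}(d)$, differentiate $\psi$ twice along the curve $\eps\mapsto\iota(\theta,t,e^{\eps J}\sigma e^{-\eps J})$. This gives
\[
r\,D^2\psi\big(T_\eta[J,\sigma],T_\eta[J,\sigma]\big)+\pair{D\psi}{T_\eta[J,[J,\sigma]]}=0.
\]
Polarize in $J$ and sum against $g(s)$. By \eqref{drift} and \eqref{tangent}, the second term becomes the derivative of $\psi$ along a tangent vector, which is zero. By \eqref{Pzeta}, $\pair{P_0(\zeta(s))}{D^2\psi}=0$.

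\smallskip
\emph{Property} (L3). Write any $y\in\Y$ as a multiple of $y(s)$ plus a vector $y'$ with $y_0'\perp\sigma$. Put $y'':=(y_0',\delta y_1',\dots,\delta y_6')$. The range of $W_\delta(y(s))$ is tangent, so $N_sW_\delta(y)=N_sW(y'')$. Since $N_s\to Q_\sigma$, Lemma \ref{lem:matrices} gives, for small $\delta$,
\begin{equation}\label{rank}
|N_sW_\delta(y)|\ge\tfrac15\sqrt d\,|y''|\ge\tfrac1{75}\sqrt d\,\|N_sW_\delta(y)\|.
\end{equation}
Using \eqref{G} twice, we find
\[
\pair{P_0(v)}{N_s}\ge\frac12\sum_a|N_sW_\delta(v_a)|^2\ge\frac d{2\cdot75^2}\sum_a\|N_sW_\delta(v_a)\|^2\ge\frac d{4\cdot75^2}\|N_sP_0(v)N_s\|.
\]
The last constant is at least $5$.

\smallskip
\emph{Property} (L2). If $\pair{P_0(v)}{N_s}=0$, then $N_sW_\delta(v_a)=0$ for all $a$. By the first inequality in \eqref{rank}, each $v_a$ is a multiple of $y(s)$. Thus $v\in y(s)\otimes\Y^{\otimes D}$. Since $v$ is totally symmetric, $v\in\R\zeta(s)$.

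\smallskip
Finally, (L2) and (N4) show that $P_0(v)\ne0$ for $v\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $\delta$ so small that Lemma \ref{lem:inj} and Proposition \ref{prop:leaf} apply. Fix $c$ as in Lemma \ref{lem:inj}, with $|c|\le1/20$. By Lemma \ref{lem:peano}, $z([-1,1])\supset B_{\delta/2}(0)$. Conditions (N2)--(N4) are invariant under dilations. After multiplying $\iota$ and $z$ by $2/\delta$, we therefore have a Nikodym family for the operator $\gf_0$ determined by $P_0$.

It remains to make the operator complete and $I$-central. Let $m_0$ be the degree of $\gf_0$ and let $B_0$ be its gradient at $I$, so that $\tr B_0=m_0$. For a large integer $k$, the matrix
\[
B:=\frac{k+m_0}{n}\,I-B_0
\]
has trace $k$ and satisfies $B\ge\frac12\|B\|I>0$. On $\V:=\V_0\oplus\R^k$, define $P(v,\xi):=P_0(v)+|\xi|^2B$. The corresponding operator is
\[
\gf(A)=\gf_0(A)\big(\pair BA/k\big)^k.
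\]
It is complete because $B>0$. Its gradient at $I$ is $B_0+B$, which is a multiple of $I$. Since
\[
\pair B{N_s}\ge\tfrac12(n-d)\|B\|\ge5\|B\|,
\]
conditions (L1)--(L3) and (N4) persist for $P$, with the field $(\zeta,0)$. So $\gf$ admits a Nikodym family, and Theorem \ref{thm:lusin} completes the proof.\qed

\begin{remark}[Operators with directionality]
If $u$ solves $\gf(D^2u)=1$, then $u(x)-t$ solves the Krylov type parabolic equation $-\partial_tu\,\gf(D_x^2u)=1$. So partial regularity also fails within the class of product operators with directionality considered in \cite{CPR}.
\end{remark}

\appendix

\section{Transversal distortions by concentration of measure}\label{AppA}

We use three standard facts about Gaussian measure \cite{Le}. If $\Xi$ is an $L$-Lipschitz function of a standard Gaussian vector, then its variance is at most $L^2$, and $\mathbf P(\Xi\le\mathbf E\Xi-t)\le e^{-t^2/(2L^2)}$. An $n\times n$ matrix with independent $N(0,1/n)$ entries has norm at most $3$ with probability at least $1-e^{-n/2}$.

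\begin{proof}[Proof of Lemma \ref{lem:matrices}]
We first show that, for $d\ge3$,
\begin{equation}\label{lowerR}
|Q_\sigma R(X)|^2\ge(d-1)|X|^2\qquad\text{if }X\perp\sigma.
\end{equation}
By invariance we may take $\omega=e_1$. Then $X=\xi e_1^T+e_1\xi^T+X'$, with $\xi\perp e_1$ and $X'=Q_\sigma X$, and $|X|^2=2|\xi|^2+|X'|^2$. By \eqref{casimir} in dimension $d-1$, the $J_\alpha$ which annihilate $e_1$ contribute $2(d-1)|X'|^2$. For $J=e_ke_1^T-e_1e_k^T$ with $k\ge2$, we have $\Pi[J,X]\Pi=e_k\xi^T+\xi e_k^T$. The traceless part of this matrix on $e_1^\perp$ has squared norm
\[
2|\xi|^2+2\xi_k^2-\frac{4\xi_k^2}{d-1}\ge2|\xi|^2.
\]
Summing over $k$ proves \eqref{lowerR}.

Now let the $\Lambda_i$ be independent matrices with independent $N(0,1/n)$ entries. Let $\mathcal X$ be the set of pairs $(\omega,y)$ of unit vectors with $y_0\perp\sigma$, and put $\Xi(\omega,y):=|Q_\sigma W(y)|$. For a fixed point of $\mathcal X$, \eqref{lowerR} and \eqref{casimir} give
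\[
\mathbf E\,\Xi^2=|Q_\sigma R(y_0)|^2+\frac{n-d}{n}\sum_{i=1}^62d|y_i|^2\ge d-1.
\]
Since $\|R(y_i)\|\le2|y_i|$, the variable $\Xi$ is a $(2/\sqrt n)$-Lipschitz function of the entries of the $\sqrt n\,\Lambda_i$. For large $d$, it follows that $\mathbf E\,\Xi\ge\frac34\sqrt d$ and
\[
\mathbf P\big(\Xi\le\tfrac12\sqrt d\big)\le e^{-nd/128}.
\]

On the event that all $\|\Lambda_i\|\le3$, \eqref{casimir} gives $\|W(y)\|\le15|y|$ and $|W(y)|\le11\sqrt d\,|y|$. The map $\omega\mapsto Q_\sigma$ is Lipschitz in operator norm, with an absolute constant. On this event, $\Xi$ is therefore $C_0\sqrt d$-Lipschitz on $\mathcal X$, with $C_0$ absolute.

The set $\mathcal X$ lies in a ball of radius $2$ in $\R^{d+7n}$. It thus contains a $1/(4C_0)$-net with at most $e^{Cn}$ points, with $C$ absolute. For large $d$ we have $e^{Cn-nd/128}+6e^{-n/2}<1$. So there is a choice of the $\Lambda_i$ with $\|\Lambda_i\|\le3$ and $\Xi>\frac12\sqrt d$ on the net. For this choice, $\Xi\ge\frac14\sqrt d$ on $\mathcal X$.
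\end{proof}

\section{Peano curves from polynomial flows}\label{AppB}

We simulate an interval map by a flow, using Branicky's two-phase device \cite{Br}. We then use a covering argument of the kind which underlies the blenders of Bonatti and D\'iaz \cite{BD}.

\begin{proof}[Proof of Lemma \ref{lem:peano}]
Let $\{v_i\}$ be a finite $\frac1{10}$-net of the closed unit ball of $\R^n$. Choose disjoint closed intervals $\Delta_i\subset(-1,1)$ of length at most $\frac1{10}$. Let $G:\R\to[-\frac74,\frac74]$ be smooth and map each $\Delta_i$ affinely and increasingly onto $[-\frac32,\frac32]$. Thus $G'\ge30$ on $\Delta_i$. Let $v:\R\to\R^n$ be smooth, with $v=v_i$ on $\Delta_i$.

\smallskip
\noindent\emph{Step 1: the flow.} Let $\alpha_0,\alpha_1,\alpha_2\ge0$ be smooth $1$-periodic functions of mean $1$, supported modulo $1$ in $(0,\frac13)$, $(\frac13,\frac23)$ and $(\frac23,1)$ respectively. For $\kappa>0$, consider
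\[
\dot q=\kappa\alpha_1(t)(G(p)-q),\qquad\dot p=\kappa\alpha_2(t)(q-p).
\]
The square $[-2,2]^2$ is forward invariant. On it, the time-one map converges in $C^1$ to $(p,q)\mapsto(G(p),G(p))$ as $\kappa\to\infty$. Let $V:=e^t\alpha_0(t)v(p)$ for $0\le t\le1$, extended periodically in $t$. Along the orbit starting at $(p,q)$ at time $0$, we have $\int_0^1e^{-t}V\,dt=v(p)$.

Cut off these data inside $(-\pi,\pi)^2$ without changing them near the square, and use $(p,q,2\pi t)$ as angular coordinates on $\T$. Take $\kappa$ large. Then approximate the right-hand sides and $V$ in $C^2$ by trigonometric polynomials, keeping the speed $2\pi$ of the third angle. We obtain polynomial maps $F$ and $V$ on $\R^6$, with $F$ tangent to $\T$. Let $H$ be the new time-one map in the variables $(p,q)$, and let $\mathcal I(p,q):=\int_0^1e^{-t}V\,dt$ along the new orbit. We may assume that, on the square, the differences
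\[
H(p,q)-(G(p),G(p))\quad\text{and}\quad\mathcal I(p,q)-v(p)
\]
and their first partial derivatives have norm at most $\frac1{100}$. In particular, $H$ maps the square into itself. Let $\eta_\theta$ be the orbit with initial angles $(\theta,0,0)$.

\smallskip
\noindent\emph{Step 2: the covering property.} Fix $|x|\le\frac12$ and $|c|\le\frac1{20}$. For $\theta\in[-1,1]$, put
\[
(p_k,q_k):=H^k(\theta,0),\qquad R_k:=e^k\Big(x-c\theta-\int_0^ke^{-t}V(\eta_\theta(t))\,dt\Big),
\]
so that $R_{k+1}=e\,(R_k-\mathcal I(p_k,q_k))$. We construct nested compact intervals $I_k$ such that $p_k:I_k\to[-1,1]$ is a diffeomorphism and, on $I_k$,
\[
\Big|\frac{dq_k}{dp_k}\Big|\le2,\qquad|R_k|\le1,\qquad\Big|\frac{dR_k}{dp_k}\Big|\le\frac1{20}.
\]
The interval $I_0=[-1,1]$ has these properties.

Given $I_k$, choose $v_i$ within $\frac1{10}$ of the value of $R_k$ at $p_k=0$. Then $|R_k-v_i|\le\frac3{20}$ on $I_k$. Where $p_k\in\Delta_i$, the derivatives of $p_{k+1}$ and $q_{k+1}$ with respect to $p_k$ differ from $G'\ge30$ by at most $\frac3{100}$, and the range of $p_{k+1}$ contains $[-1,1]$. Let $I_{k+1}$ be the subinterval of $I_k$ on which $p_k\in\Delta_i$ and $|p_{k+1}|\le1$. There $|dq_{k+1}/dp_{k+1}|\le2$, and
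\[
|R_{k+1}|\le e\Big(\frac3{20}+\frac1{100}\Big)<1,\qquad\Big|\frac{dR_{k+1}}{dp_{k+1}}\Big|\le\frac e{29}\Big(\frac1{20}+\frac3{100}\Big)<\frac1{20}.
\]
This completes the induction. For $\theta\in\bigcap_kI_k$ we have $e^{-k}R_k\to0$; that is,
\[
x=c\theta+\int_0^\infty e^{-t}V(\eta_\theta(t))\,dt.\qedhere
\]
\end{proof}

\end{document}
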